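\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Grad's Equation in Convex Planar Domains\\ with Applications to Steady Euler Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Grad's equation for an adiabatic plasma, including the terms with the second derivative of the rearrangement, in every smooth uniformly convex planar domain. No symmetry or smallness is assumed. The solution is $C^1$, has exactly one critical point, and is $C^\infty$ everywhere else, so the plasma has smooth nested flux surfaces and no current sheet. The same proof gives a steady Euler flow whose streamlines enclose prescribed areas. The main difficulty is a lower bound for the gradient. We derive it from a cone of monotonicity for $\Delta u=f(u)$ that requires no bound on $f$.
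\end{abstract}

\section*{Introduction}

We look for solutions $u:\Omega\subset\R^2\to\R$ of Grad's equation
\begin{equation}\label{grad}
\Delta u=-\mu'(u)(u^{*\prime})^\gamma-\gamma\mu(u)(u^{*\prime})^{\gamma-2}u^{*\prime\prime}
-\tfrac12(\nu^2)'(u)(u^{*\prime})^2-\nu^2(u)u^{*\prime\prime},
\end{equation}
with the total flux normalized by $u=1$ on $\partial\Omega$ and $\min u=0$. Here
$$u^*(V):=\inf\{t:|u<t|\ge V\}$$
is the increasing rearrangement, $|u<t|$ is the area of a sublevel set, and the derivatives of $u^*$ are taken at $V=|u<u(x)|$. The domain $\Omega$ is bounded and convex, and its boundary is $C^\infty$ with positive curvature. We take $\gamma>1$ and nonnegative profiles $\mu,\nu\in C^\infty([0,1])$ satisfying one of the following:
\begin{itemize}
\item[(a)] $\nu>0$ and $\gamma\le2$;
\item[(b)] $\mu>0$, and either $\nu>0$ or $\nu\equiv0$.
\end{itemize}
Case (a) contains the physical exponent $\gamma=5/3$ and lets the gas pressure vanish at the wall. Case (b) contains the model equation $\Delta u=-u^{*\prime\prime}$.
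\bigskip

Equation \eqref{grad} comes from the work of Grad, Hu and Stevens \cite{ghs} on slowly evolving plasmas. Its derivation presupposes that the level curves of $u$ are regular, so that $u^{*\prime\prime}$ makes sense, and the basic question is whether such solutions exist. Much of the theory concerns a simplified equation, whose right hand side is a function of the measure of the level sets. Mossino and Temam \cite{mt} proved existence for it, and Caffarelli and Tomasetti \cite{ct} treated fully nonlinear operators. Caffarelli, Farah and Restrepo \cite{cfr} obtained uniqueness and sharp regularity, and describe the corresponding theory for Grad's own equations as wide open. For the model $\Delta u=-u^{*\prime\prime}$, Laurence and Stredulinsky developed a variational theory and an approximation by free boundary problems in a series of papers beginning with \cite{ls1}. In \cite{ls2} they showed that regularity improves once $|\nabla u|$ is bounded below. The same bound is the hypothesis for interior $C^{2,\alpha}$ regularity in \cite{ct}.

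The incompressible limit of \eqref{grad} is related to a problem of Arnold \cite{ak}: find an extremal of the Dirichlet integral among the area preserving deformations of a given function. Such an extremal is the stream function of a steady Euler flow. Solutions close to a known one were constructed in \cite{wv,cdg}. For the different problem in which the distribution of the vorticity is prescribed, see \cite{cs,n}.
\bigskip

Our contribution is to \textbf{prove the lower bound for the gradient, and with it existence, for large data in every domain as above}. To our knowledge this is new for both problems, and also for the model equation. The idea is to use the total pressure and the direction of $\nabla u$ as coordinates. Along a curve of constant total pressure, the balance of forces says that a certain positive measure on the circle of directions has its barycenter at the origin. This prevents $\nabla u$ from turning through an angle $\pi$ in a small disc, which is enough to start the regularity theory.

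Several ingredients are known. The relation between pressure and direction is used by Gui, Li, Xie and Xu \cite{glxx}, and the equation for the direction by Hamel and Nadirashvili \cite{hn}. The injectivity of the coordinates is an argument of Rad\'o--Kneser--Choquet type, compare \cite{an}. On $\partial\Omega$, the barycenter condition is the Pohozaev identity for translations, which is central in the recent work on the Lane--Emden equation \cite{bcdt,clpzz}. The final bootstrap follows the idea of \cite{ls2}.

We do not prove uniqueness, minimality of the energy, or regularity beyond $C^1$ at the single critical point.
\bigskip

Section 1 introduces the coordinates, and Section 2 states the results. The proof has four steps:
\begin{itemize}
\item find cones of monotonicity, independently of the nonlinearity (Section 3);
\item estimate solutions with constant current in a core of area $\delta$ (Section 4);
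\item construct these solutions by a degree argument (Section 5);
\item let $\delta\to0$ and show that the core shrinks to a point (Section 6).
\end{itemize}
The results quoted from the literature are stated in Appendix A.

\section{Preliminary Definitions}

\begin{defn}
Let $P:(-\infty,1]\to[0,\infty)$ be Lipschitz and $f:=-P'$. The pair $(u,P)$ is \textbf{admissible} if
\begin{itemize}
\item $u\in W^{2,p}(\Omega)$ for all $p<\infty$, and $\Delta u=f(u)$ a.e.;
\item $u=1$ on $\partial\Omega$ and $u<1$ in $\Omega$;
\item $u$ has exactly one critical point $x_0$ in $\Ob$, it is smooth near $x_0$ and near $\partial\Omega$, and $D^2u(x_0)>0$.
\end{itemize}
\end{defn}

Away from $x_0$ we write
$$\nabla u=w\,n,\qquad w=|\nabla u|,\qquad n=(\cos\theta,\sin\theta),\qquad \tau=n^\perp=(-\sin\theta,\cos\theta).$$
The level sets are $C^1$ Jordan curves, and $\kappa:=\dv n=\theta_\tau$ is their curvature. The symmetry of $D^2u$ and the equation read
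\begin{equation}\label{frame}
w_\tau=w\theta_n,\qquad w_n+w\theta_\tau=f(u).
\end{equation}
Let $\oint_t$ denote integration over $\{u=t\}$ with respect to arc length. We set $V(t)=|u<t|$ and
$$L=\oint_t1,\qquad K=\oint_tw,\qquad \rho=\oint_t\frac1w,\qquad A=\oint_t\frac1{w^3},\qquad I=\oint_t\frac\kappa{w^2}.$$
For a vector field $X\in W^{1,p}$, the divergence theorem and the coarea formula give
\begin{equation}\label{diff}
\frac d{dt}\oint_tX\cdot n=\oint_t\frac{\dv X}w .
\end{equation}
Using \eqref{frame} and the isoperimetric inequality, we obtain
\begin{equation}\label{levels}
V'=\rho,\qquad K'=f\rho,\qquad \rho'=2I-fA,\qquad K\rho\ge L^2\ge4\pi V.
\end{equation}
With $Z=n/w$ we also have
\begin{equation}\label{young}
I(t)=\int_{\{u=t\}}Z_1\,dZ_2-Z_2\,dZ_1,\qquad I'=2\oint_t\frac{\det DZ}{w}.
\end{equation}
The first formula, read as a Young integral (Theorem \ref{tools}), defines $I$ on every regular level of a $C^{1,3/4}$ function. The second follows from Stokes' theorem after smoothing $Z$. The differential identities above hold on any band of levels without critical points.

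\begin{defn}
The \textbf{total pressure} is $e:=\frac12w^2+P(u)$. We put
$$e_0=e(x_0),\qquad m(t)=\min_{\{u=t\}}e,\qquad M(t)=\max_{\{u=t\}}e.$$
We denote by $g(\theta)$ the value of $e$ at the point of $\partial\Omega$ with outer normal $(\cos\theta,\sin\theta)$.
\end{defn}

Note that $w^2\le2e$ and $m(t)>P(t)$. From \eqref{frame},
\begin{equation}\label{CR}
\nabla e=w^2(\nabla\theta)^\perp .
\end{equation}
Equivalently, the $\R^2$-valued form $e\,dx-\nabla u\,du$ is closed. This is the balance of forces. In particular
\begin{equation}\label{force}
\oint_1e\,n=0 .
\end{equation}

\begin{lemma}\label{hodo}
For an admissible pair, $g<e_0$, and $(\theta,e)$ is a homeomorphism from $\Ob\setminus\{x_0\}$ onto $\{(\theta,s)\in S^1\times\R:g(\theta)\le s<e_0\}$.
\end{lemma}

\begin{proof}
By \eqref{CR}, the nonconstant map $\Psi=\exp(-e+i\theta)$ is locally quasiregular in $\Omega\setminus\{x_0\}$. So it is open and discrete, with positive local index (Theorem \ref{qr}). Replace $x_0$ by its circle of directions. As $D^2u(x_0)>0$, the map $\Psi$ extends continuously to the resulting closed annulus. It sends the two boundary circles homeomorphically, preserving orientation, onto the polar curves of radii $\exp(-g(\theta))$ and $\exp(-e_0)$.

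Off these curves, the degree at $\exp(-s+i\theta)$ is therefore $\mathbf 1_{s>g(\theta)}-\mathbf 1_{s>e_0}$. Points of degree $1$ have exactly one preimage, and the others have none. Every point of the two curves is a limit of points of nonpositive degree, so by openness it has no interior preimage. Finally, every value of $\theta$ occurs near $x_0$, whence $g<e_0$.
\end{proof}

We call the curves $\theta=\text{const}$ \textbf{rays}. Each ray joins $\partial\Omega$ to $x_0$, and $e$ increases strictly along it. We will use four consequences.

\begin{enumerate}
\item[(H1)] The functions $e$ and $\theta$ have no local extrema in $\Omega\setminus\{x_0\}$, and $x_0$ is the maximum point of $e$. Following rays, we see that $m$ and $M$ are nonincreasing, that $e>m(t)$ in $\{u<t\}$, and that $e\le M(t)$ in $\{u\ge t\}$.

\item[(H2)] The change of variables is $d\theta\,ds=w^2|\nabla\theta|^2dx$. In particular, for $h\ge0$,
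$$\int_\Omega h(e)\,w^2|\nabla\theta|^2\le2\pi\int_0^\infty h(s)\,ds .$$

\item[(H3)] Let $z(\theta,s)$ be the inverse map, extended by $z(\theta,s)=z(\theta,g(\theta))$ for $s<g(\theta)$. It is continuous and, by Theorem \ref{qr}, of class $W^{1,2}_{loc}$ on $\{s<e_0\}$. So it is absolutely continuous on almost every coordinate line. Since $|z_s|=1/|\nabla e|$ for $s>g$, we have $\iint|\partial_s(u\circ z)|^2\,d\theta\,ds\le|\Omega|$.

\item[(H4)] $L(t)\le L(1)$. Indeed, put $h(s)=(2(s-P(t)))^{-1/2}$, which is smooth and decreasing on $[m(t),e_0]$. For a.e. $t$, Stokes' theorem gives
$$L'(t)=\oint_th(e)\,\theta_\tau=2\pi h(e_0)-\int_{\{u<t\}}h'(e)\,w^2|\nabla\theta|^2>0 .$$
\end{enumerate}

\section{Main result}

\begin{thm}\label{main}
With the setting of the introduction, there are $x_0\in\Omega$ and
$$u\in C^1(\Ob)\cap C^\infty(\Ob\setminus\{x_0\})$$
with the following properties.
\begin{enumerate}
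\item[(i)] $u=1$ on $\partial\Omega$, $\min u=u(x_0)=0$, and $\nabla u\ne0$ in $\Ob\setminus\{x_0\}$. The sets $\{u=t\}$, $0<t\le1$, are smooth nested Jordan curves.
\item[(ii)] $u^*\in C^1([0,|\Omega|])\cap C^\infty((0,|\Omega|])$, and $u^{*\prime}>0$ on $[0,|\Omega|]$.
\item[(iii)] Equation \eqref{grad} holds at every $x\ne x_0$. Its right hand side is integrable, and the equation holds in $\Omega$ in the sense of distributions.
\end{enumerate}
\end{thm}

\begin{thm}\label{euler}
Let $\rho_*\in C^\infty([0,1])$ be positive, with $\int_0^1\rho_*=|\Omega|$. There are $u\in C^1(\Ob)\cap C^\infty(\Ob\setminus\{x_0\})$ satisfying (i) and $f\in C^\infty((0,1])\cap L^1(0,1)$ such that
$$\Delta u=f(u)\ \text{ in }\mathcal D'(\Omega),\qquad |u<t|=\int_0^t\rho_*\quad(0\le t\le1).$$
In particular, $\nabla^\perp u$ is a steady Euler flow.
\end{thm}

\begin{cor}
Let $u_0\in C^\infty(\Ob)$ be constant on $\partial\Omega$, with a single critical point in $\Ob$, which is nondegenerate. Then there is an area preserving homeomorphism $\phi$ of $\Ob$, which is a smooth diffeomorphism outside one point, such that $u_0\circ\phi$ is the stream function of a continuous steady Euler flow.
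\end{cor}

\begin{proof}
Normalize $u_0$ to be $0$ at the critical point and $1$ on $\partial\Omega$. By the Morse lemma, $\rho_*=\frac d{dt}|u_0<t|$ is smooth and positive on $[0,1]$. Let $u$ be given by Theorem \ref{euler}. For each of $u$ and $u_0$, take as coordinates the level $t$ and the time $\sigma\in\R/\rho_*(t)\mathbb Z$ along the Hamiltonian flow, measured from a fixed gradient line. The area element is $dt\,d\sigma$ in both cases. Let $\phi$ match points with equal coordinates.
\end{proof}

We now set up the approximating problem. Write $q=1/\rho$ and
$$\Pi(t,q)=\mu(t)q^\gamma+\tfrac12\nu(t)^2q^2,\qquad a(t,q)=q^2\,\Pi_q(t,q)>0 .$$
Since $u^*$ is the inverse of $V$, we have $u^{*\prime}=q$ and $u^{*\prime\prime}=q\,dq/dt$. So \eqref{grad} says exactly that
$$\Delta u=-P'(u),\qquad P(t)=\Pi(t,q(t)).$$
We impose this law outside a core of area $\delta$. Inside the core we take $\Delta u$ constant.

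\begin{defn}
Let $0<\delta<|\Omega|/2$ and $\beta\ge0$. A \textbf{$(\delta,\beta)$-solution} is an admissible pair such that $V(0)=\delta$, $f$ equals a constant $\lambda$ on $\{t<0\}$, and $P(t)-\beta\Pi(t,q(t))$ is constant on $[0,1]$.
\end{defn}

Necessarily $\lambda=K(0)/\delta>0$. The last condition means that
\begin{equation}\label{law}
f=\beta(a\rho'-\Pi_t)\quad\text{on }(0,1).
\end{equation}
By \eqref{levels}, this is equivalent to
\begin{equation}\label{law2}
f=\beta\,\frac{2aI-\Pi_t}{1+\beta aA}\quad\text{on }(0,1).
\end{equation}

\begin{rmk}\label{boot}
Formula \eqref{law2} gains a derivative. Suppose that $u\in W^{k,p}$ for some $k\ge2$ and all $p<\infty$, on a band of positive levels where $w>0$. Repeated use of \eqref{diff} and \eqref{young} gives $\rho,A,I\in W^{k-1,p}$. Hence $f\in W^{k-1,p}$, and $u\in W^{k+1,p}$ on a smaller band, which may include $\partial\Omega$. In particular, a $(\delta,\beta)$-solution is smooth in $\{u>0\}$.
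\end{rmk}

\begin{lemma}\label{approx}
For every $0<\delta<|\Omega|/2$ there is a $(\delta,1)$-solution.
\end{lemma}

We need estimates for three families of solutions:
\begin{itemize}
\item[$\mathcal F_1$:] $\delta$ is arbitrary, $\beta=1$, and $P=\Pi$ on $[0,1]$;
\item[$\mathcal F_2$:] $\delta$ is arbitrary, $\beta\ge1$, $\Pi=\frac12\rho_*^2q^2$, and $\min_{[0,1]}P=0$;
\item[$\mathcal F_3$:] $\delta$ is fixed, $0\le\beta\le1$, and $P=\beta\Pi$ on $[0,1]$.
\end{itemize}
They lead to Theorem \ref{main}, Theorem \ref{euler} and Lemma \ref{approx}, respectively.

\begin{prop}\label{est}
Uniformly in each family,
\begin{equation}\label{avg}
K+P\le C\quad\text{and}\quad c\le\rho\le C\quad\text{on }[0,1],\qquad u\ge-C .
\end{equation}
For every $t_*>0$, uniformly in each family, $w$ is bounded below by a positive constant on $\{u\ge t_*\}$, and each derivative of $u$ is bounded there. In $\mathcal F_3$ we also have $|f|\le C$, and $w\ge c$ on $\{u\ge-c\}$.
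\end{prop}

\begin{ex}
For $\Delta u=-u^{*\prime\prime}$ in the disc $B_R$, a radial solution satisfies $4\pi(Vu^{*\prime})'=-u^{*\prime\prime}$. This gives
$$u(x)=\frac{\log(1+4\pi^2|x|^2)}{\log(1+4\pi^2R^2)} .$$
\end{ex}

\section{Cones of Monotonicity}

The next result concerns points where $e$ is nearly minimal on a level curve. This includes all points where $w$ is small, because $e-m(u)\le w^2/2$. No bound on $f$ is assumed.

\begin{prop}\label{cone}
For every $N\ge1$ there are $\eps,r>0$, depending only on $N$ and $\Omega$, with the following property. Let $(u,P)$ be admissible, with $u\ge-N$ and $g\le N$. Let $y,y'\in\Omega$ be at distance at least $1/N$ from $\partial\Omega$, and suppose that
$$u(y')\ge u(y),\qquad |y'-x_0|\ge\frac1N,\qquad e(y)+\frac1N\le e(y')\le N,$$
$$e(y)\le m(u(y))+\eps .$$
Then $x_0\notin B_r(y)$, and $\theta(B_r(y))$ is contained in an arc of length $\pi-\eps$.
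\end{prop}

\begin{proof}
The constants $c,C$ depend only on $N$ and $\Omega$, and $\eps<1/(4N)$ will be fixed at the end. Put
$$t=u(y),\qquad s=m(t),\qquad b=\frac1{2N},\qquad D=\{s<e<s+b\}.$$
By (H1), $P<s$ on $[t,1]$. Define
$$R(t')=\int_t^{t'}\sqrt{2(s-P)_+}\,.$$

\textit{Step 1: two discs.} By \eqref{CR}, (H2) and $w^2\le2e$, the function $\min(e,N+1)$ has Dirichlet integral at most $C$. Given $\eta\le1/(4N)$, Theorem \ref{tools}(1) gives circles about $y$ and $y'$, with radii in $[r(\eta),\eta]$, on which this function oscillates by at most $\eta$.

About $y'$ take $\eta=1/(4N)$. The circle meets the ray from $y'$ to $x_0$, on which $e\ge s+2b$. By (H1),
\begin{equation}\label{highdisc}
e\ge s+b\quad\text{in }B_c(y').
\end{equation}

About $y$ take $\eta=\eps$, and call the disc $B$. The Jordan curve $z(\cdot,e(y))$ passes through $y$ and encloses $x_0$ and $y'$, so it meets $\partial B$. Thus $|e-s|\le2\eps$ on $\partial B$. Consequently $\partial B$ misses the ray from $y'$ to $x_0$, whose diameter exceeds that of $B$. So $x_0\notin\overline B$, and by (H1)
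\begin{equation}\label{lowdisc}
|e-s|\le2\eps\quad\text{in }B,\qquad B_{r(\eps)}(y)\subset B\subset B_\eps(y).
\end{equation}

\textit{Step 2: a lower bound for $R$.} In $B_c(y')\cap\{u\ge t\}$ we have $w^2\ge2b$. Following an integral curve of $n$ from $y'$, we reach a point where $e\ge s+b$ and $u\ge t+3h$, with $h=h(N,\Omega)>0$. By (H1), $e$ takes all values in $[s,s+b]$ on every level $t'\in[t,t+3h]$. Since $|\nabla e|/w^2=|\nabla\theta|$, for a.e. such $t'$,
$$\frac12\log\frac b{s-P(t')}\le\int_s^{s+b}\frac{d\sigma}{2(\sigma-P(t'))}\le\oint_{t'}\mathbf 1_D|\nabla\theta| .$$
The integral of the right side in $t'$ is at most $\int_Dw|\nabla\theta|\le C$, by (H2). Jensen's inequality on $[t,t+h]$ now gives
\begin{equation}\label{Rlow}
R(t+h)\ge c .
\end{equation}

\textit{Step 3: the curve $e=s$ rises above the level $t+h$.} Let $0\le\zeta\le1$ be supported in $(t+h,t+3h)$, with $|\zeta'|\le C$ and $\int\zeta\ge c$. Put $U=\zeta(u\circ z)$. We claim that
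\begin{equation}\label{mass}
J:=\int_{S^1}U(\theta,s)^2\,d\theta\ge c .
\end{equation}
Let $k>J$. Integrating by parts in $\sigma$ over $S^1\times(s,s+b)$ and using (H3),
$$X:=\iint\frac{U^2}{(k+\sigma-s)^2}\le\frac Jk+2\iint\frac{U|U_\sigma|}{k+\sigma-s}\le1+C\sqrt X .$$
Hence $X\le C$. On a.e. level in the support of $\zeta$,
$$\log\Big(1+\frac bk\Big)\le\oint_{t'}\frac{\mathbf 1_D|\nabla e|}{k+e-s}.$$
Multiply by $\zeta(t')$ and integrate. Since $w\le C$ in $D$, we get from (H2)
$$c\log\Big(1+\frac bk\Big)\le\int_D\frac{\zeta(u)\,w^3|\nabla\theta|}{k+e-s}\le C\sqrt X\le C .$$
So $k\ge c$ for every $k>J$, which is \eqref{mass}.

\textit{Step 4: the balance of forces.} Let $Y\in C^1(\Ob;\R^2)$ satisfy $Y(y)=0$ and $dY=(e-s)\,dx-\nabla u\,du$. Put $\Gamma=Y+R(u)\,n$, so that
\begin{equation}\label{dGamma}
d\Gamma=(e-s)\,dx-\big(w-R'(u)\big)\,n\,du+R(u)\,\tau\,d\theta .
\end{equation}
Consider the closed curve $z(\cdot,s)$. On its part inside $\Omega$ we have $e=s$ and $w=R'(u)$. On its part in $\partial\Omega$ we have $du=0$ and $dx=\tau\,d\theta/\kappa$. Therefore
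\begin{equation}\label{closing}
\Gamma(z(\theta_2,s))-\Gamma(z(\theta_1,s))=\int_{\theta_1}^{\theta_2}Q\,\tau\,d\theta,
\end{equation}
where
$$Q(\theta)=R\big(u(z(\theta,s))\big)+\frac{(g(\theta)-s)_+}{\kappa_{\partial\Omega}(\theta)} .$$
To justify \eqref{closing}, let $s$ vary in the definitions of $Y$ and $R$, with $t$ fixed. The computation is valid for a.e. $s$ by (H3), and both sides are continuous in $s$.

By (H1), $u\ge t$ on the curve $z(\cdot,s)$. Together with \eqref{Rlow}, \eqref{mass} and \eqref{closing}, this gives
\begin{equation}\label{Q}
0\le Q\le C,\qquad\int_{S^1}Q\,d\theta\ge c,\qquad\int_{S^1}Q\,\tau\,d\theta=0 .
\end{equation}

\textit{Step 5: $\Gamma$ along rays.} We claim that
\begin{equation}\label{rays}
|\Gamma(z(\theta,s_1))-\Gamma(z(\theta,s))|\le C\sqrt\eps\qquad\text{if }|s_1-s|\le2\eps .
\end{equation}
By continuity we may assume that $z(\theta,\cdot)$ is absolutely continuous between $s$ and $s_1$. The last term of \eqref{dGamma} vanishes on a ray. The first contributes $\int_s^{s_1}(\sigma-s)z_\sigma\,d\sigma$, which is $O(\eps)$ after an integration by parts. The second contributes $-n\int_s^{s_1}H(\sigma,u)\,u_\sigma\,d\sigma$, where
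$$H(\sigma,t')=\sqrt{2(\sigma-P(t'))_+}-\sqrt{2(s-P(t'))_+}\,.$$
By the one-dimensional area formula, this last integral equals
$$\int_{-N}^1\sum_i\pm H(\sigma_i,t')\,dt',$$
where the $\sigma_i$ are the successive crossings of the level $t'$. For a.e. $t'$ they are finite in number and the signs alternate. The function $H$ is monotone in $\sigma$ and $|H|\le2\sqrt\eps$, so the alternating sum is $O(\sqrt\eps)$. This proves \eqref{rays}.

\textit{Step 6: conclusion.} By \eqref{lowdisc}, $w\le C$ in $B$, and hence $|\Gamma|\le C\eps$ in $B$. By \eqref{rays}, $|\Gamma(z(\theta,s))|\le C\sqrt\eps$ for all $\theta\in\theta(B)$. Suppose that the connected set $\theta(B)$ contains an arc $[\theta_1,\theta_1+\pi-\eps]$. Multiplying \eqref{closing} by $-n(\theta_1)$, we find
$$\int_{\theta_1}^{\theta_1+\pi}Q\sin(\theta-\theta_1)\,d\theta\le C\sqrt\eps .$$
The last identity of \eqref{Q} transfers this bound to the opposite half circle, so
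$$\int_{S^1}Q\,|\sin(\theta-\theta_1)|\,d\theta\le C\sqrt\eps .$$
By the first two properties in \eqref{Q}, the left side is at least $c$. This is impossible if $\eps$ is small.
\end{proof}

\section{Gradient Bounds}

In this section we prove Proposition \ref{est}. We begin with an inequality of Harnack type at the wall.

\begin{lemma}\label{wall}
Every admissible pair satisfies $P(1)+K(1)^2\le C(\Omega)\,m(1)$.
\end{lemma}

\begin{proof}
Let $\alpha(k)$ and $\ell(k)$ be the area of $\{\log e<k\}$ and its perimeter relative to $\Omega$. Let $\Theta(k)=|\{\theta:\log g(\theta)<k\}|$. Since $|\nabla\log e|^2\le2w^2|\nabla\theta|^2/e$, the coarea formula, the Cauchy--Schwarz inequality and (H2) give
$$\ell^2\le2\Theta\,\alpha'\qquad\text{for a.e. }k .$$
While $\alpha\le|\Omega|/2$, the trace and relative isoperimetric inequalities give $\Theta+\sqrt\alpha\le C\ell$, and so $\sqrt\alpha\le C\alpha'$. Hence $\alpha(k)>|\Omega|/2$ for $k\ge\log m(1)+C$.

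We also have $\int\ell^2dk\le4\pi|\Omega|$. Given $\eta>0$, there is therefore some $k\le\log m(1)+C(\eta)$ such that $\{\log e>k\}$ has total perimeter less than $\eta$. This set is connected, being a union of final segments of rays, so its diameter is less than $\eta$. For $\eta$ small there is a unit vector $\xi$ with $n\cdot\xi\ge\frac12$ on $\partial\Omega\cap\{\log e>k\}$. Then \eqref{force} gives $\oint_1e\le C\exp k\le Cm(1)$, and the lemma follows.
\end{proof}

\begin{lemma}
The bounds \eqref{avg} hold.
\end{lemma}

\begin{proof}
On every level $t\in[0,1]$,
\begin{equation}\label{mean}
m(1)\rho\le m(t)\rho\le\oint_t\frac ew=\frac K2+P\rho .
\end{equation}
Recall also that $\int_0^1\rho=|\Omega|-\delta$.

\textit{Families $\mathcal F_1$ and $\mathcal F_3$.} Put
$$\Lambda=\frac\gamma{\gamma-1}\mu q^{\gamma-1}+\nu^2q,\qquad G=K+\beta\Lambda .$$
Then $q\Lambda_q=\Pi_q$ and $c\,q\Lambda\le\Pi\le q\Lambda$. From $K'=-P'\rho$ we get
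$$G'=\beta\Big(\frac{\mu'}{\gamma-1}\,q^{\gamma-1}+\nu\nu'q\Big).$$
Either (a) or (b) implies $|G'|\le C(1+\rho)G$. So $G$ is comparable to $G_1:=G(1)$ on $[0,1]$.

One of $K(1)$ and $\beta\Lambda(1,q(1))$ is at least $G_1/2$. In both cases Lemma \ref{wall} gives
$$m(1)\ge c\,G_1\varphi(G_1),\qquad\varphi(x):=\min\big(x,x^{1/(\gamma-1)}\big).$$
The right side of \eqref{mean} is at most $G$, so $\rho\le C/\varphi(G_1)$. As $\int_0^1\rho\ge|\Omega|/2$, we conclude that $G_1\le C$.

On some level $\rho\le|\Omega|$. There $\Lambda\ge c$ and $K\ge4\pi\delta/|\Omega|$, so $G_1\ge c$ in both families. Hence $\rho\le C$. The bound $\rho\ge c$ follows from $\Lambda\le C$ in $\mathcal F_1$, and from $K\rho\ge4\pi\delta$ in $\mathcal F_3$. It implies $P\le C$.

\textit{Family $\mathcal F_2$.} Put $\omega=\rho_*/\rho$ and $\omega_0=\min\omega$, so that $P=\frac\beta2(\omega^2-\omega_0^2)$. The function $G=K+\beta\rho_*(\omega-\omega_0)$ satisfies $G'=\beta\rho_*'(\omega-\omega_0)$, and so $|G'|\le CG$. On a level where $P=0$, (H4) gives
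$$m(1)\le\tfrac12\min w^2\le\tfrac12(L/\rho)^2\le C\omega_0^2 .$$
By Lemma \ref{wall}, $G(1)\le C\omega_0$. Therefore
\begin{equation}\label{incomp}
K+\beta(\omega-\omega_0)\le C\omega_0\quad\text{on }[0,1].
\end{equation}
In particular $\omega_0\le\omega\le C\omega_0$, and the value of $\int_0^1\rho$ forces $c\le\omega_0\le C$. The bounds on $K$, $P$ and $\rho$ follow.

\textit{The core.} For $t<0$ we have $K=\lambda V$, so $\rho\ge4\pi/\lambda$ by \eqref{levels}. Hence $|\min u|\le\lambda\delta/4\pi=K(0)/4\pi\le C$.
\end{proof}

\begin{lemma}\label{point}
For every $t_0\in(0,1)$, uniformly in each family,
$$e\le C\ \text{ on }\{u\ge t_0\},\qquad M-P\ge c\ \text{ on }[t_0,1].$$
In $\mathcal F_3$ this also holds for some fixed $t_0<0$, with $t_0>\min u$.
\end{lemma}

\begin{proof}
By \eqref{mean}, $m\le C_0$ on $[0,1]$. Suppose that $X:=\log(M(t_0)/C_0)$ is positive. On each level in $(0,t_0)$, $e$ takes all values between $C_0$ and $M(t_0)$. Thus, by (H2),
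$$t_0X\le\int_{\{u>0,\ C_0<e<M(t_0)\}}w\,|\nabla\log e|\le\Big(\int_0^1K\Big)^{1/2}(4\pi X)^{1/2}.$$
This bounds $M(t_0)$. For $t\ge0$ we have $M-P\ge K/(2\rho)\ge c(\delta+t)$, by \eqref{levels}.

In $\mathcal F_3$ we have $\lambda\le C$, so $e\le e_0=P(0)+\lambda|\min u|\le C$. Moreover $e_0\ge M(0)\ge P(0)+c$, which gives $|\min u|\ge c$. For $t<0$, (H1) gives $M(t)-P(t)\ge c-\lambda|t|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{est}]
Fix levels $t_0<t_1<\dots<t_4<\min(t_*,\frac12)$, with $t_0$ as in Lemma \ref{point}. In $\mathcal F_3$ take all of them negative. We know that $w\le C$ on $\{u\ge t_0\}$.

\textit{Step 1: cones at every point.} We claim that there is a uniform $r>0$ such that, whenever $u(y)\ge t_2$, the set $\theta(B_r(y)\cap\Ob)$ lies in an arc of length $\pi-c$.

In a uniform neighborhood of $\partial\Omega$ we have $u>\frac12$, and $f$ is smooth on $[\frac12,1]$. By Theorem \ref{planes} there is a uniform $d>0$ such that $u_\xi\ge0$ in the cap of height $d$ in any direction $\xi$. If $\dist(y,\partial\Omega)\le d/2$, then $B_{d/4}(y)\cap\Omega$ lies in these caps for an arc of directions of length $c$. This proves the claim for such $y$.

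Next let $\dist(y_1,\partial\Omega)\ge d/4$ and $u(y_1)\ge t_1$. An integral curve of $n$ from $y_1$ reaches a point at distance $d/4$ from $\partial\Omega$. The cone at that point shows that $|u\ge u(y_1)|\ge c$. As $\rho\le C$ on $[0,1]$, it follows that $u(y_1)\le1-c$. The whole level curve through $y_1$ is thus at distance at least $c$ from both $\partial\Omega$ and $x_0$. Let $y'$ be a maximum point of $e$ on this curve. By Lemma \ref{point}, there is a uniform $c_1>0$ such that Proposition \ref{cone} applies to $y_1$ and $y'$ whenever $w(y_1)\le c_1$.

Now let $\dist(y,\partial\Omega)\ge d/2$ and $u(y)\ge t_2$, and take a disc about $y$ of small fixed radius. If it contains a point where $w\le c_1$, the previous paragraph proves the claim. Otherwise $\int|\nabla\theta|^2\le C$ on the disc, by (H2). Then Theorem \ref{tools}(1) and (H1) show that $\theta$ oscillates by at most $1$ on a smaller uniform disc.

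\textit{Step 2: an integral estimate.} Cover $\{u\ge t_2\}$ by a bounded number of these discs. Choose cutoffs $\chi_j$ supported in them, with bounded gradients and $\sum\chi_j^2=1$ on $\{u\ge t_2\}$. Choose unit vectors $\xi_j$ with $n\cdot\xi_j\ge c$ on the support of $\chi_j$. We use each cutoff twice, with two directions that form a definite angle. Let $\zeta$ vanish below $t_2$ and equal $1$ above $t_3$, and put $\phi_j=\chi_j\zeta(u)$. Then
$$\int\zeta(u)^2\frac{|D^2u|^2}{w^2}\le C\,W,\qquad W:=\sum_j\int\phi_j^2\,|\nabla\log u_{\xi_j}|^2 .$$
The field $\nabla u_\xi-\xi\Delta u$ is divergence free. Hence
$$\int_\Omega\nabla u_\xi\cdot\nabla\psi-f(u)\,\psi_\xi=\oint_1\psi\,\big((\xi\cdot\tau)\,w_\tau-\kappa\,u_\xi\big).$$
Take $\xi=\xi_j$ and $\psi=\phi_j^2/u_{\xi_j}$. The right side becomes
$$\oint_1\chi_j^2\Big(\frac{\xi_j\cdot\tau}{\xi_j\cdot n}\,(\log w)_\tau-\kappa\Big).$$
It is bounded after an integration by parts, because $\oint_1|\log w|\le K(1)+\rho(1)$.

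The field $X=\sum_j\xi_j\phi_j^2/u_{\xi_j}$ satisfies $X\cdot n=\zeta(u)^2/w$. By \eqref{diff}, $\int f(u)\dv X=\int f\,(\zeta^2\rho)'\,dt$. Summing over $j$, we obtain
\begin{equation}\label{key}
W+\int f\,(\zeta^2\rho)'\,dt\le C\sqrt W+C .
\end{equation}
The negative levels contribute $\lambda\zeta(0)^2\rho(0)\ge0$ to the integral. On $(0,1)$, either $\beta=0$ and $f=0$, or \eqref{law} gives
$$f\rho'=\frac{f^2}{\beta a}+\frac{\Pi_t}a\,f\ge-C|f| .$$
So the integral in \eqref{key} is at least $-C\int\zeta(u)|\Delta u|\ge-C\sqrt W$. Thus $W\le C$, and consequently
\begin{equation}\label{H2}
\int\zeta(u)^2\frac{|D^2u|^2}{w^2}+\int_{t_3}^1f^2\,dt\le C .
\end{equation}

\textit{Step 3: the lower bound.} By \eqref{H2}, and since $w|\log w|\le C$, the function $\zeta(u)\log w$ has bounded Dirichlet integral. Its trace is bounded in $L^1(\partial\Omega)$, so it is bounded in $W^{1,2}(\Omega)$. Trudinger's inequality gives $\int_{\{u\ge t_3\}}w^{-12}\le C$.

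Consider a disc with $B_{2r}\cap\Omega\subset\{u\ge t_3\}$. Let $\chi$ be a cutoff for $B_r$ in $B_{2r}$. By \eqref{H2}, the length of any level curve inside $B_r$ is at most
$$\oint_t\chi=\int_{\{u<t\}}\dv(\chi n)\le Cr .$$
The coarea formula gives $\int_{B_r\cap\Omega}f(u)^2w\le Cr$. By H\"older's inequality,
\begin{equation}\label{morrey}
\int_{B_r\cap\Omega}\frac{|f(u)|}w\le(Cr)^{1/2}\Big(\int_{B_r\cap\Omega}w^{-3}\Big)^{1/2}\le Cr^{5/4}.
\end{equation}

Take a disc of small fixed radius centered on $\{u\ge t_4\}$, intersected with $\Omega$. There put $F=\log w-i\theta$, with a bounded branch of $\theta$. Then $|\bar\partial F|=|f(u)|/(2w)$. By \eqref{morrey} and Theorem \ref{tools}(2), the Cauchy transform of $\bar\partial F$ is bounded in $C^{1/4}$. Subtracting it from $F$ leaves a holomorphic function that is bounded in $L^2$. Its imaginary part is bounded, and is bounded in $C^{1/4}$ along $\partial\Omega$, where $\theta$ is the angle of the normal. By the boundary H\"older estimate for harmonic functions, on a smaller disc the derivative of this holomorphic function is $O(\dist(\cdot,\partial\Omega)^{-3/4})$. Hence $F$ is bounded there, and $w\ge c$ on $\{u\ge t_4\}$.

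\textit{Step 4: higher derivatives.} Now \eqref{young} and \eqref{H2} give $\int_{t_4}^1|I|+|I'|\le C$, so $I$ is bounded. From \eqref{law2},
\begin{equation}\label{fbound}
|f|\le\frac{2|I|+C}A\quad\text{on }(0,1).
\end{equation}
So $f$ is bounded on $[t_4,1]$. The right side of \eqref{law2} is a smooth function of $(t,\rho,A,I)$, whose derivatives on the relevant range are bounded uniformly in $\beta\ge0$. The $W^{2,p}$ estimate and Remark \ref{boot} finish the proof.
\end{proof}

\section{Existence for the Approximating Problem}

We deform the problem to the torsion problem, and we follow only solutions with one critical point. The first half of the deformation is an equation of the type studied in \cite{mt,ct}, with a step function on the right hand side.

\begin{proof}[Proof of Lemma \ref{approx}]
Let $\mathcal X$ be the space of $C^{1,3/4}(\Ob)$ functions that vanish on $\partial\Omega$. Let $\mathcal O$ consist of those $v\in\mathcal X$, positive in $\Omega$, for which there is $h>0$ such that
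$$|v>h|=\delta,\qquad\nabla v\ne0\ \text{ on }\{v\le h\}.$$
The set $\mathcal O$ is open, and $h$ is a continuous function of $v$. Put $u=1-v/h$.

The curves $\{u=t\}$, $0\le t\le1$, have $C^1$ parametrizations that depend continuously on $(t,v)$, locally in $v$. Along them, $Z$ depends continuously on $(t,v)$ in $C^{2/3}$. So $\rho$, $A$ and $I$ are continuous in $(t,v)$, the last by Theorem \ref{tools}(3). Let $f_{\beta,v}(t)$ be the right side of \eqref{law2}. For $-1\le\beta\le1$ define $T_\beta v\in\mathcal X$ by
$$-\Delta T_\beta v=\begin{cases}1&\text{in }\{v>h\},\\ |\beta|&\text{in }\{v<h\},\text{ if }\beta\le0,\\ h\,f_{\beta,v}(u)&\text{in }\{v<h\},\text{ if }\beta\ge0.\end{cases}$$
This map is continuous from $[-1,1]\times\mathcal O$ to $W^{2,p}$ for every $p<\infty$. It is therefore locally compact as a map into $\mathcal X$.

Let $\Sigma$ be the set of pairs $(\beta,v)$ such that $v=T_\beta v$ and $v$ has exactly one critical point, which is nondegenerate. For $\beta\ge0$ these are members of $\mathcal F_3$ with $\lambda=1/h$, by \eqref{levels} and Remark \ref{boot}. For $\beta\le0$ they are admissible, with the normalization $P(1)=0$. The map $T_{-1}$ is constant, and its value is the torsion function. By Theorem \ref{torsion}, this gives a point of $\Sigma$.

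\textit{$\Sigma$ is open in the set of fixed points.} A fixed point close to an element of $\Sigma$ has all its critical points near the given one. There $-\Delta v=1$, so the two functions are close in $C^2$.

\textit{Limits of sequences in $\Sigma$.} Take $(\beta_j,v_j)\in\Sigma$, and pass to subsequences freely. If $\beta_j\ge0$, then $h_j=\delta/K_j(0)\in[c,C]$. Proposition \ref{est} shows that $v_j$ converges in $\mathcal X$ to a fixed point $v\in\mathcal O$.

If $\beta_j\le0$, then $\mathbf 1_{\{v_j>h_j\}}\le-\Delta v_j\le1$. So $v_j\to v$ in $\mathcal X$, $v_j\ge c\dist(\cdot,\partial\Omega)$, and $h_j\to h>0$. Put $u=1-v/h$, and let $\chi$ be the weak limit of $\mathbf 1_{\{u_j<0\}}$. Then
$$h\Delta u=|\beta|+(1-|\beta|)\chi\ge\chi .$$
Since $\Delta u=0$ a.e. on $\{u=0\}$, we get $\chi=\mathbf 1_{\{u<0\}}$ and $|u<0|=\delta$.

In both cases $\Delta u=f(u)$, the total pressures converge uniformly, and $\nabla u\ne0$ on $\partial\Omega$. Moreover, for each critical value $t$ of $u$, the function $f$ is nonnegative and nonincreasing on a neighborhood of $(-\infty,t]$.

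\textit{There is no critical value above the minimum.} Suppose that $\nabla u(y)=0$ and $t=u(y)>\min u$. Apply Hopf's lemma in a disc contained in $\{u<t\}$ that touches $\{u=t\}$. It gives a noncritical point on the level $t$. Near it there is a noncritical point $y'$ with $u(y')>t$ and $e(y')>e(y)$.

For large $j$, Proposition \ref{cone} applies to $u_j$, $y$ and $y'$, with $N$ independent of $j$. In the limit, $u_\xi\ge0$ near $y$ for an open arc of directions $\xi$. Since $f$ is nonincreasing, $u_\xi$ is superharmonic near $y$. It vanishes at $y$, and hence in a neighborhood of $y$. So the set of critical points on the level $t$ is open and closed in $\Omega$, which is absurd.

\textit{The minimum is nondegenerate and unique.} Let $y$ be a minimum point of $u$. By (H1), $e_j\le P_j(\min u_j)$, so $e$ attains its maximum at $y$. Suppose that $D^2u(y)$ is singular. In suitable coordinates centered at $y$,
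$$u=u(y)+\tfrac\lambda2x_2^2+H,$$
where $H$ is harmonic and $H=O(|x|^3)$. If $H\equiv0$, analyticity would put a whole line in $\{u<0\}$. So $H$ has a leading homogeneous term $H_k$, with $k\ge3$, and
$$e-e(y)=\lambda\,(x_2\partial_2H_k-H_k)+O(|x|^{k+1}).$$
The polynomial in parentheses is not zero, because $x_1^{k-1}x_2$ is not harmonic. On the unit circle it contains only the frequencies $k$ and $k-2$, so it has mean zero. It therefore takes positive values, a contradiction. Thus every critical point of $u$ is a nondegenerate minimum. Each of them is a limit of critical points of $u_j$, so there is only one.

We have shown that $\Sigma$ is compact. Choose a bounded neighborhood of $\Sigma$ such that, on its closure, $T$ is defined and compact and has no fixed points outside $\Sigma$. The degree at $\beta=-1$ is $1$. By Theorem \ref{LS}, $\Sigma$ contains a point with $\beta=1$.
\end{proof}

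\section{Regularity at the Axis}

It remains to remove the core. We must rule out that it collapses onto a curve, or that it leaves a concentrated current behind.

\begin{proof}[Proof of Theorems \ref{main} and \ref{euler}]
Let $\delta_j\to0$. For Theorem \ref{main} take $(u_j,P_j)$ in $\mathcal F_1$. For Theorem \ref{euler} take them in $\mathcal F_2$, with $\beta_j\to\infty$. The latter exist by Lemma \ref{approx}, applied with $\mu=\beta_j\rho_*^2/2$, $\nu=0$ and $\gamma=2$.

By Proposition \ref{est}, a subsequence of $\max(u_j,0)$ converges uniformly to a function $u$, and the critical points $x_j$ converge to a point $x_0$ of $S:=\{u=0\}$. The convergence is smooth on compact subsets of $\Ob\setminus S$, where $\nabla u\ne0$. Likewise $P_j\to P$ and $\rho_j\to\rho$ smoothly on compact subsets of $(0,1]$. The positive levels of $u$ are Jordan curves, and
$$|u<t|=\int_0^t\rho,\qquad c\le\rho\le C .$$
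In particular $|S|=0$. Outside $S$ we have $\Delta u=f(u)$, with $f=-P'$. In the first case $P=\Pi(t,1/\rho)$, so \eqref{grad} holds outside $S$. In the second case \eqref{incomp} and $\int_0^1\rho=|\Omega|$ give $\rho=\rho_*$.

\textit{Step 1: the total pressure has a limit at $S$.} The functions $m$ and $M$ of the limit are nonincreasing, and $e_*:=m(0+)$ is finite by \eqref{mean}. Suppose that $e(y')>e_*$ at some $y'\in\Omega\setminus S$. Fix a small $t>0$, take $j$ large, and let $y$ be a minimum point of $e_j$ on $\{u_j=t\}$. Proposition \ref{cone} applies to $u_j$, $y$ and $y'$, with $N$ independent of $t$ and $j$. So $\{u_j\le t\}$ contains a sector with vertex $y$, radius $r$ and opening $\eps$. Hence
$$\eps r^2/2\le\delta_j+Ct,$$
which fails for small $t$ and large $j$. Therefore $e\le e_*$, and $e(x)\to e_*$ as $u(x)\to0$. In particular, $w$ is bounded and $A\ge c$.

\textit{Step 2: the current is integrable.} Put
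$$E=\oint_tw|\nabla\theta|^2,\qquad D=\oint_t\frac{|\nabla\theta|^2}w .$$
By (H2) for $u_j$ and Step 1, $\int_0^1E\le2\pi e_*$. We have $|I|\le\oint_t|\nabla\theta|w^{-2}\le\sqrt{AD}$. Since $|w_\tau|\le w|\nabla\theta|$, we also have
$$\frac DE\le\max_{\{u=t\}}w^{-2}\le\frac A\rho+\sqrt{AD}\,.$$
It follows that $\sqrt{D/A}\le E+\sqrt{E/\rho}$. Inequality \eqref{fbound} passes to the limit, and gives $|f|\le C(E+1)$. So $f\in L^1(0,1)$, and $P$ is continuous on $[0,1]$. By Step 1, $w$ tends to a constant $w_0$ as $u\to0$.

\textit{Step 3: the forces balance across $S$.} The functions $e_j$ are eventually bounded on each compact subset of $\Omega\setminus\{x_0\}$. Otherwise there would be points $y_j'$ approaching $S$, with $|y_j'-x_j|\ge c$ and $e_j(y_j')\ge e_*+2$. The proof of \eqref{highdisc}, applied to $\min(e_j,e_*+2)$, would give discs of fixed radius on which $e_j\ge e_*+1$. This contradicts $e_j\to e\le e_*$ almost everywhere.

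Let $\Phi_j=(\partial_1u_j-i\partial_2u_j)^2$, and define $\Phi$ from $u$ in the same way. Then $\bar\partial\Phi_j=-2\,\partial\big(P_j(u_j)\big)$ and $|\Phi_j|+2P_j(u_j)=2e_j$. By dominated convergence,
\begin{equation}\label{hopf}
\bar\partial\Phi=-2\,\partial\big(P(u)\big)
\end{equation}
in $\mathcal D'(\Omega\setminus\{x_0\})$. As $\Phi$ and $P(u)$ are bounded, \eqref{hopf} holds in $\mathcal D'(\Omega)$.

\textit{Step 4: $S$ is a point.} Since $P(u)$ is continuous, \eqref{hopf} and Theorem \ref{tools}(4) show that $\Phi$ has locally vanishing mean oscillation. Suppose that $w_0>0$. Then $|\Phi|\ge c$ a.e. in $\Omega$. For small $r$, the averages of $\Phi$ over discs of radius $r$ therefore define a continuous function without zeros on the closed Jordan domain $\{u\le\frac12\}$. On its boundary these averages converge uniformly to $w^2\exp(-2i\theta)$, which has winding number $-2$. This is impossible, so $w_0=0$.

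Consequently $L(t)\le\rho(t)\max_{\{u=t\}}w\to0$ as $t\to0$. Each of these curves encloses $S$, so $S=\{x_0\}$, and $u\in C^1(\Ob)$ with $\nabla u(x_0)=0$. Since $\nabla u$ is bounded and $f(u)\in L^1(\Omega)$, the equation holds across $x_0$ in the sense of distributions. This proves Theorem \ref{euler}, and parts (i) and (iii) of Theorem \ref{main}. Finally, $\Pi$ is strictly increasing in $q$, so the continuity of $P$ implies that of $q$ on $[0,1]$. This proves (ii).
\end{proof}

\begin{rmk}
The proof neither uses nor asserts that the level curves are convex. It is natural to expect that $u$ is smooth at $x_0$, with a positive definite Hessian. Our estimates degenerate as $t_*\to0$ and do not give this.
\end{rmk}

\appendix
\section{Appendix}

Besides the standard linear theory of \cite{gt}, we have used the following results.

\begin{thm}[Quasiregular maps, \cite{aim}]\label{qr}
Let $\Psi\in W^{1,2}_{loc}$ be a nonconstant continuous map from a planar domain to $\R^2$. Suppose that $|D\Psi|^2\le k\det D\Psi$ a.e., with $k$ locally bounded. Then $\Psi$ is open and discrete, has positive local index, and has positive Jacobian a.e. If $\Psi$ is injective, its inverse is of the same class with the same distortion, and the chain rule and the change of variables formula hold.
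\end{thm}

\begin{thm}[Moving planes, \cite{gnn,fln}]\label{planes}
There is $d_0(\Omega)>0$ such that the following holds for $d\le d_0$. Let $u$ be a $C^2$ solution of $\Delta u=f(u)$ in $\{x\in\Ob:\dist(x,\partial\Omega)\le2d\}$, with $f$ Lipschitz, $u=1$ on $\partial\Omega$ and $u<1$ inside. Then, for every unit vector $\xi$, we have $u_\xi\ge0$ in the cap $\{x\in\Omega:x\cdot\xi>\max_{y\in\Ob}y\cdot\xi-d\}$.
\end{thm}

This is the usual statement near the boundary. Its proof uses the equation only in the caps and their reflections.

\begin{thm}[Makar-Limanov, \cite{ml}]\label{torsion}
The solution of $-\Delta v=1$ in $\Omega$, $v=0$ on $\partial\Omega$, has exactly one critical point, and it is nondegenerate.
\end{thm}

\begin{thm}[Leray--Schauder, see \cite{d}]\label{LS}
Let $\mathcal X$ be a Banach space, $\mathcal U\subset[-1,1]\times\mathcal X$ bounded and relatively open, and $T:\overline{\mathcal U}\to\mathcal X$ continuous and compact. If $T_\beta v\ne v$ on the relative boundary of $\mathcal U$, then $\deg(\mathrm{id}-T_\beta,\mathcal U_\beta,0)$ does not depend on $\beta$.
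\end{thm}

\begin{thm}[See \cite{aim,gt,y}]\label{tools}\mbox{}
\begin{enumerate}
\item[(1)] (Courant--Lebesgue) Let $\psi\in W^{1,2}(B_\eta)$ be continuous and $0<r<\eta$. On some concentric circle with radius in $(r,\eta)$, $(\operatorname{osc}\psi)^2\le2\pi\int|\nabla\psi|^2/\log(\eta/r)$.
\item[(2)] (Morrey) If $h$ is supported in $\Ob$ and $\int_{B_r}|h|\le r^{5/4}$ for all discs, then the Cauchy transform of $h$ is bounded in $C^{1/4}$ by $C(\Omega)$.
\item[(3)] (Young) For $\alpha>\frac12$, the Stieltjes integral $\int_{S^1}\psi_1\,d\psi_2$ exists and is a bounded bilinear form on $C^\alpha(S^1)$.
\item[(4)] If $\Phi$ is bounded, $h$ is continuous and $\bar\partial\Phi=\partial h$, then $\Phi$ has locally vanishing mean oscillation. This holds because the Beurling transform maps $C_c$ into $VMO$.
\end{enumerate}
\end{thm}

\end{document}
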